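\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ssf}{\sqsubseteq}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\acl}{acl}
\setlist{font=\textup}

\begin{document}

\title{Every Arithmetical Set Is a Spectrum of Computable Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{03C57, 03D45, 03C35, 03C15}

\begin{abstract}
The countable models of a theory which is uncountably but not countably categorical form a chain $\mathcal{M}_0 \prec \mathcal{M}_1 \prec \cdots \prec \mathcal{M}_\omega$. The spectrum problem asks which subsets of $\omega+1$ have the form $\{k : \mathcal{M}_k \text{ has a computable copy}\}$. We show that every arithmetical subset of $\omega+1$ does, and that the theory can be taken to be strongly minimal. For example, there is a strongly minimal theory whose computable models are exactly those of finite even dimension.

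The saturated models of our theories have finite Scott rank. For strongly minimal theories with this property we obtain a complete solution of the spectrum problem: their spectra are exactly the arithmetical sets.
\end{abstract}

\maketitle

\section{Introduction}

Classification by dimension goes back to Steinitz, and it is the simplest form that a classification of structures can take. Its general setting was found by Baldwin and Lachlan \cite{BL}. If a complete theory $T$ is uncountably categorical but not countably categorical, then up to isomorphism its countable models form an elementary chain
\[ \mc{M}_0 \prec \mc{M}_1 \prec \cdots \prec \mc{M}_\omega, \]
with $\mc{M}_0$ prime and $\mc{M}_\omega$ saturated. The basic examples are the strongly minimal theories, in whose models every definable set of elements is finite or cofinite. In these theories algebraic closure gives a notion of dimension, and if $\acl(\emptyset)$ is infinite then $\mc{M}_k$ is the model of dimension $k$.

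We are concerned with which members of this chain can be computed. (Languages are assumed to be computable, and a structure with domain $\omega$ is computable if its atomic diagram is.)

\begin{definition}
The \emph{spectrum of computable models} of such a theory $T$ is
\[ \Spec(T) = \{ k \leq \omega : \mc{M}_k \text{ has a computable copy}\}. \]
\end{definition}

\noindent The \emph{spectrum problem}, formulated by Khoussainov, Nies, and Shore \cite{KNS}, asks which subsets of $\omega+1$ are spectra. Harrington \cite{Har} and Khisamiev \cite{Khi} showed that a decidable theory has spectrum $\omega+1$. Other spectra have been found a few at a time since 1978. They include:
\begin{enumerate}
\item $\{0\}$, by Goncharov \cite{Gon}, and $[0,r]$, by Kudaibergenov \cite{Kud};
\item $[0,\omega)$ and $[1,\omega]$, by Khoussainov, Nies, and Shore \cite{KNS};
\item $\{1\}$, by Nies \cite{Nies};
\item $\{\omega\}$, by Hirschfeldt, Khoussainov, and Semukhin \cite{HKS};
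\item $\{0,\omega\}$, by Andrews \cite{And}, and $[0,r] \cup \{\omega\}$, by Andrews and Mermelstein \cite{AM21}.
\end{enumerate}
In every earlier example known to us, $\Spec(T) \cap \omega$ is an interval. Under additional hypotheses on the language and the geometry there are strong restrictions; for instance, a disintegrated strongly minimal theory in a finite language has spectrum $\emptyset$, $\{0\}$, or $\omega+1$ \cite{AMed}. See also \cite{AM22}. In general, Nies \cite{Nies} observed that every spectrum is $\Sigma^0_3(\emptyset^{(\omega)})$.

We come to this problem from the gap between definability and computability in Scott analysis. Let $\leq_\alpha$ be the standard back-and-forth relations. By Karp's theorem \cite{Karp}, for $\alpha \geq 1$ we have $\bar a \leq_\alpha \bar b$ exactly when every infinitary $\Pi_\alpha$ formula true of $\bar a$ is true of $\bar b$. Chen, Gonzalez, and Harrison-Trainor \cite{CGHT} found optimal definitions of the back-and-forth types, and proved an omitting types theorem which passes from a structure $\mc{M}$ to a structure $\mc{N} \leq_\alpha \mc{M}$ omitting given unsupported types. Their definitions are not effective, and Andrews, Gonzalez, and Zhu \cite{AGZ} showed that this is unavoidable. The Baldwin--Lachlan chain is the simplest place to ask the same question about building models. Moving down the chain omits the type of an independent tuple, and moving up realizes it. Does the computability of some models in the chain ever force the computability of another?

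\medskip
We show that it does not. Call $S \subseteq \omega+1$ \emph{arithmetical} if $S \cap \omega$ is.

\begin{theorem}\label{thm:main}
For every arithmetical $S \subseteq \omega+1$ there is a strongly minimal theory $T$, with $\acl(\emptyset)$ infinite, such that $\Spec(T) = S$.
\end{theorem}

\noindent Thus every finite or cofinite set is a spectrum, as is the set of even numbers, and no level of the arithmetical hierarchy contains all spectra. To our knowledge it was open whether $\{0,2\}$ is a spectrum, and whether a spectrum can be both infinite and coinfinite.

A countable structure has \emph{finite Scott rank} if there is $r < \omega$ such that any two of its tuples which are $\equiv_r$-equivalent are automorphic. Our examples have this property, and for such theories Theorem \ref{thm:main} is best possible.

\begin{theorem}\label{thm:char}
For $S \subseteq \omega+1$, the following are equivalent:
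\begin{enumerate}
\item $S$ is arithmetical.
\item $S$ is the spectrum of a strongly minimal theory whose countable saturated model has finite Scott rank.
\end{enumerate}
\end{theorem}

\noindent What remains of the general spectrum problem is the gap between the arithmetical sets and Nies's bound, which we do not close.

\begin{question}
Is every spectrum of computable models arithmetical?
\end{question}

The proof of Theorem \ref{thm:main} has three parts. In Section \ref{sec:amalg} we carry out Hrushovski's construction \cite{Hru} with each relation confined to a definable set, which we call its guard. In Sections \ref{sec:theories} and \ref{sec:build} we use guards to define a family of theories, and give a criterion for their models to have computable copies. In Section \ref{sec:prevent} we choose the theory so that the remaining models have none. Theorem \ref{thm:char} is proved in Section \ref{sec:scott}.

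Several of the ingredients are borrowed. The use of Hrushovski constructions in infinite languages to produce spectra is due to Andrews \cite{And}. We hide relations behind quantifiers as Marker did \cite{Mar}, using unique witnesses as in Goncharov and Khoussainov \cite{GK}. We use growing lists of labels to keep hold of an element of an opposing structure, a familiar method in computable categoricity (see, e.g., \cite{DKLLMT}). The saturated model is made noncomputable by coding into the types of independent tuples, in the spirit of \cite{KNS}. The new ingredient is a relation which can be exchanged for another one effectively in models of every dimension except one. It is described in Section \ref{sec:theories}.

\section{Amalgamation with guarded relations}\label{sec:amalg}

The arguments of this section are adapted from Hrushovski \cite{Hru}; see also Ziegler's exposition \cite{Zie}. We give the proofs because we need guards, infinitely many symbols, and a way of counting solutions which behaves well when relations are deleted.

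\subsection{Predimension and templates}

Fix a countable relational language $\mc{L}$ whose symbols have positive arity. An \emph{edge} of an $\mc{L}$-structure is a true atomic fact $P(\bar a)$ with $P \in \mc{L}$. The tuple $\bar a$ may have repetitions. An edge \emph{lies in} a set if all of its entries belong to the set, and \emph{meets} the set if some entry does. For a finite subset $X$ of a structure $\mc{M}$, let
\[ \delta(X) = |X| - \#\{\text{edges lying in } X\}, \qquad d(X) = \min\{\delta(Y) : X \subseteq Y \subseteq \mc{M},\ Y \text{ finite}\}. \]
In this section all structures are assumed to have $\delta(X) \geq 0$ for every finite $X$, and we identify subsets with induced substructures. The function $\delta$ is submodular: $\delta(X \cup Y) + \delta(X \cap Y) \leq \delta(X) + \delta(Y)$.

A subset $A$ is \emph{self-sufficient} in $\mc{M}$, written $A \ssf \mc{M}$, if $\delta(X \cap A) \leq \delta(X)$ for every finite $X \subseteq \mc{M}$. Equivalently, at most $|X \setminus A|$ edges lie in $X$ but not in $A$. This relation is transitive, and it is preserved by deleting edges. For finite $A$ it is equivalent, by submodularity, to $\delta(A) = d(A)$. The \emph{free amalgam} of $\mc{M}_1$ and $\mc{M}_2$ over their intersection $A$ is their union, with no further edges. If $A \ssf \mc{M}_1$, then $\mc{M}_2$ is self-sufficient in the free amalgam.

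\begin{definition}
A \emph{template} $\pi$ over a finite set $F$, called its \emph{base}, consists of a nonempty finite set $C$ of new points and exactly $|C|$ edges on $F \cup C$, such that:
\begin{itemize}
\item every edge meets $C$, and every point of $F$ is on some edge;
\item every nonempty proper subset $C_0$ of $C$ is met by more than $|C_0|$ edges.
\end{itemize}
\end{definition}

\noindent Taking complements, the second condition says:
\begin{equation}\label{eq:min}
\text{if } \emptyset \neq C_0 \subsetneq C, \text{ then fewer than } |C_0| \text{ edges of } \pi \text{ lie in } F \cup C_0.
\end{equation}
For $F \subseteq \mc{M}$, let $\mc{M}[\pi]$ be $\mc{M}$ together with the new points and edges of $\pi$. By \eqref{eq:min}, $\mc{M} \ssf \mc{M}[\pi]$. Conversely, suppose that $A \ssf B$ are finite and $\delta(A) = \delta(B)$. Then $B$ is reached from $A$ by finitely many extensions of this form, all self-sufficient in $B$: at each step take a minimal proper extension with the same value of $\delta$.

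A \emph{solution} of $\pi$ in $\mc{M}$ is the image of an injection $C \to \mc{M} \setminus F$ which, together with the identity on $F$, sends the edges of $\pi$ to edges of $\mc{M}$. We call these the edges of the solution; $\mc{M}$ may have other edges on the same points. Let $\chi_{\mc{M}}(\pi)$ be the largest number of pairwise disjoint solutions, and let
\[ \mu(\pi) = \begin{cases} 1 & \text{if } |C| = 1, \\ |F|+1 & \text{if } |C| > 1. \end{cases} \]
We say that $\pi$ is \emph{overfull} in $\mc{M}$ if $\chi_{\mc{M}}(\pi) > \mu(\pi)$, and that $\mc{M}$ is \emph{bounded} if no template is overfull in it.

\begin{lemma}\label{lem:count}
Let $\mc{M} \ssf \mc{N}$ and let $\pi$ be a template over $F \subseteq \mc{N}$.
\begin{enumerate}
\item If $F \subseteq \mc{M}$, then each solution of $\pi$ is contained in $\mc{M}$ or disjoint from $\mc{M}$.
\item If $\mc{M}$ is bounded and $\pi$ is overfull in $\mc{N}$, then $\pi$ has a solution none of whose edges lies in $\mc{M}$. If $\pi$ has more than one new point, this solution can be taken disjoint from $\mc{M}$.
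\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be a solution which meets $\mc{M}$. If $D \not\subseteq \mc{M}$, then more than $|D \setminus \mc{M}|$ edges of $D$ fail to lie in $\mc{M}$. When $F \subseteq \mc{M}$ this contradicts $\mc{M} \ssf \mc{N}$, which proves (1).

When $F \not\subseteq \mc{M}$, the same inequality holds even if $D \subseteq \mc{M}$, since some edge of $D$ meets $F \setminus \mc{M}$. Disjoint solutions have no edges in common. So in this case, applying $\mc{M} \ssf \mc{N}$ to the union of $F$ with $r$ disjoint solutions meeting $\mc{M}$, we get $r \leq |F \setminus \mc{M}|$.

For (2), take $\mu(\pi)+1$ disjoint solutions. Suppose that $\pi$ has more than one new point and that all of these solutions meet $\mc{M}$. Then $F \subseteq \mc{M}$ by the last estimate, so they are all contained in $\mc{M}$ by (1), contradicting boundedness. If $\pi$ has one new point, then the two solutions have one edge each, and by boundedness these do not both lie in $\mc{M}$.
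\end{proof}

\begin{lemma}\label{lem:amalg}
Let $\mc{N}$ be the free amalgam of bounded structures $\mc{M}_1$ and $\mc{M}_2$ over $A$, where $A$ is self-sufficient in both. If $\pi$ is overfull in $\mc{N}$, then its base is contained in $A$, and it has a solution in $\mc{M}_1 \setminus A$ and a solution in $\mc{M}_2 \setminus A$.
\end{lemma}

\begin{proof}
Both $\mc{M}_1$ and $\mc{M}_2$ are self-sufficient in $\mc{N}$. By Lemma \ref{lem:count}(2), there is a solution $D_1$ with no edge lying in $\mc{M}_2$. All of its edges then lie in $\mc{M}_1$, so the base of $\pi$ is contained in $\mc{M}_1$. By symmetry the base is contained in $A$. Now $D_1$ is not contained in $\mc{M}_2$, so it is disjoint from $\mc{M}_2$ by Lemma \ref{lem:count}(1). The other solution is found symmetrically.
\end{proof}

\subsection{Guards and closed structures}

Call a first-order formula \emph{absolute} if, whenever $\mc{M} \ssf \mc{N}$, it holds of the same tuples from $\mc{M}$ in both structures. Quantifier-free formulas are absolute, and the absolute formulas are closed under Boolean combinations.

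We need one other kind of example. For a finite $\Gamma \subseteq \mc{L}$, define $\delta_\Gamma$ in the same way as $\delta$, but counting only the edges with symbols in $\Gamma$. Let
\[ d_{\Gamma,m}(\bar x) = \min\{\delta_\Gamma(X) : \bar x \subseteq X,\ |X| \leq m\}, \]
where $\min \emptyset = \infty$. The condition $d_{\Gamma,m}(\bar x) \leq r$ is first-order. It is absolute because $\mc{M} \ssf \mc{N}$ implies $\delta_\Gamma(X \cap \mc{M}) \leq \delta_\Gamma(X)$.

\begin{definition}
Suppose that each symbol $P(\bar x)$ is assigned an absolute formula $\gamma_P(\bar x)$, its \emph{guard}. Let $\mc{K}$ be the class of bounded structures which satisfy $\forall \bar x\, (P(\bar x) \to \gamma_P(\bar x))$ for every $P$. A structure $\mc{M} \in \mc{K}$ is \emph{closed} if no extension $\mc{M}[\pi]$ belongs to $\mc{K}$.
\end{definition}

\noindent Self-sufficient substructures of members of $\mc{K}$ are in $\mc{K}$, and so are unions of $\ssf$-chains in $\mc{K}$.

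\begin{lemma}\label{lem:total}
Suppose that the guard of $P(\bar x,y)$ does not involve $y$. Then every closed structure satisfies $\forall \bar x\,(\gamma_P(\bar x) \leftrightarrow \exists y\, P(\bar x,y))$.
\end{lemma}

\begin{proof}
Suppose that $\mc{M}$ is closed and $\mc{M} \models \gamma_P(\bar a)$. Let $\pi$ have one new point $y$ and the edge $P(\bar a,y)$. All guards hold in $\mc{M}[\pi]$, so some template is overfull there. By Lemma \ref{lem:count}(2) this template has one new point, and $P(\bar a,y)$ is the edge of one of its solutions. The edge of a second solution lies in $\mc{M}$. Hence $y$ is not in the base, and the second edge is $P(\bar a,b)$ for some $b \in \mc{M}$.
\end{proof}

\begin{theorem}\label{thm:hru}
Suppose that infinitely many unary symbols have guard $\top$. Then the closed structures are the models of a complete strongly minimal theory. In these models $\acl(\emptyset)$ is infinite, $d(X)$ is the dimension of $X$, and every isomorphism between finite self-sufficient subsets is elementary.
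\end{theorem}

\begin{proof}
To obtain a closed structure, build a chain of finite members of $\mc{K}$ from the empty structure. Consider each template infinitely often, and adjoin it whenever the result is in $\mc{K}$. Let $\mc{M}$ be the union. If $\mc{M}[\pi]$ were in $\mc{K}$, then so would be $A[\pi]$ for every late enough $A$ in the chain, and $\pi$ would have been adjoined infinitely often. So $\mc{M}$ is closed. Every closed structure is infinite, because each unary symbol with guard $\top$ holds somewhere by Lemma \ref{lem:total}, and no point satisfies two of them.

The class $\mc{K}$ is elementary. For $\mc{M} \in \mc{K}$, we have $\mc{M}[\pi] \notin \mc{K}$ exactly when an edge of $\pi$ fails its guard or some template is overfull. By Lemma \ref{lem:count}(2), an overfull template has a solution using only edges of $\pi$, so there are finitely many to check. A first-order statement about $\mc{M}[\pi]$ translates into one about $\mc{M}$ and the base of $\pi$. Thus the closed structures form an elementary class. Note also that $d$ does not change in elementary extensions.

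\begin{claim}\label{cl:embed}
Let $\mc{M}$ be closed, let $A \ssf \mc{M}$ be finite, and let $A \ssf B \in \mc{K}$ with $B$ finite and $\delta(B) = \delta(A)$. Then $B$ is isomorphic over $A$ to a self-sufficient subset of $\mc{M}$.
\end{claim}

\begin{proof}
By induction we may assume that $B = A[\pi]$. The free amalgam $\mc{M}[\pi]$ satisfies all guards, since $\mc{M}$ and $B$ are self-sufficient in it. So some template is overfull. By Lemma \ref{lem:amalg}, its base is in $A$ and it has solutions $D_1 \subseteq B \setminus A$ and $D_2 \subseteq \mc{M} \setminus A$. Since $A$ is self-sufficient, the only edges of $A \cup D_i$ which do not lie in $A$ are those of the solution. So $A \cup D_1 \cong A \cup D_2$ over $A$, and $A \cup D_1 = B$ by \eqref{eq:min}. Finally $\delta(A \cup D_2) = d(A)$, so $A \cup D_2 \ssf \mc{M}$.
\end{proof}

\begin{claim}\label{cl:alg}
In a closed structure, if $d(X \cup \{b\}) = d(X)$, then $b \in \acl(X)$.
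\end{claim}

\begin{proof}
Work in a sufficiently saturated and homogeneous elementary extension. By submodularity there is a least finite $A \supseteq X$ with $\delta(A) = d(X)$. It is fixed setwise by the automorphisms over $X$, so $A \subseteq \acl(X)$. The point $b$ belongs to a finite $B \supseteq A$ with $\delta(B) = \delta(A)$, and by induction it suffices to treat the case $B = A[\pi]$. The conjugates of $B \setminus A$ over $A$ are solutions of $\pi$. Any two are equal or disjoint by Lemma \ref{lem:count}(1), so there are at most $\mu(\pi)$ of them.
\end{proof}

Let $\mc{M}$ and $\mc{M}'$ be $\omega$-saturated closed structures. We check that the isomorphisms $A \to A'$ between finite self-sufficient subsets, which include the empty map, form a back-and-forth system. Let $b \in \mc{M}$. If $d(A \cup \{b\}) = d(A)$, use Claim \ref{cl:embed}. Otherwise $A \cup \{b\}$ is self-sufficient and has no edge through $b$. By Claim \ref{cl:alg} the same is true of $A' \cup \{b'\}$ for any $b' \notin \acl(A')$, so we may send $b$ to $b'$.

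It follows that the theory is complete and that these isomorphisms are elementary. It also follows that the points which increase $d$ over a finite self-sufficient set all have the same type over it, and that this type is not algebraic. Together with Claim \ref{cl:alg}, this shows that the theory is strongly minimal and that $d$ is its dimension function. The points satisfying unary symbols have $d = 0$, so $\acl(\emptyset)$ is infinite.
\end{proof}

\section{A family of theories with hidden relations}\label{sec:theories}

Fix $n \geq 2$ and let $Z = \emptyset^{(n)}$. Fix a computable sequence $(j_i)_{i \in \omega}$ in which every natural number occurs infinitely often. We use a computable language $\mc{L}$ in which every symbol has a \emph{level}. Below, $\bar u$ has length $j_i+1$.
\begin{itemize}
\item At level $n$ there are symbols $R_i(\bar u)$ and $L_{i,r}(\bar u,w)$, for $i,r \in \omega$.
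\item At level $n+1$ there are symbols $H_i(\bar u,z)$ and $Q_i(\bar u,z,w)$ for $i \in \omega$, symbols $W_e(x_1,\ldots,x_e,w)$ for $e \geq 1$, and infinitely many \emph{spare} symbols of each arity.
\item Recursively, for each symbol $P(\bar x)$ of positive level other than the $R_i$ and $H_i$, there is a symbol $P'(\bar x,w)$ whose level is one lower.
\end{itemize}
Let $\mc{L}_0$ be the set of symbols of level $0$. Fix a computable increasing sequence of finite sets $\Gamma_m$ with union $\mc{L}$, such that each of $R_i$ and $H_i$ is in $\Gamma_m$ exactly when $i < m$.

Our theories depend on two parameters, which will be chosen in Section \ref{sec:prevent}:
\begin{itemize}
\item a uniformly $Z$-computable sequence of sets $E_i \subseteq \omega$;
\item a sequence of ordinals $\ell_e \leq \omega$ such that the relation $m \leq \ell_e$ is $\Sigma^0_2(Z)$.
\end{itemize}
Let $m_i = \sup E_i \leq \omega$, where $\sup \emptyset = 0$. We say that $i$ is \emph{frozen} if $E_i$ is finite and \emph{released} otherwise. Put
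\[ \Gamma^-_m = \Gamma_m \setminus \{R_i : m_i > m\}, \qquad d_m = d_{\Gamma_m,m}, \qquad d^-_m = d_{\Gamma^-_m,m}. \]
Then $d \leq d_m \leq d^-_m$, and on each tuple $d_m$ is nonincreasing in $m$ with limit $d$.

Spare symbols have guard $\top$. The other guards are as follows.
\[
\begin{array}{ll}
P'(\bar x,w): & \neg P(\bar x). \\[3pt]
R_i(\bar u): & \top \text{ if $i$ is frozen, and } \bot \text{ otherwise.} \\[3pt]
L_{i,r}(\bar u,w): & \top \text{ if } r < |E_i|, \text{ and } R_i(\bar u) \text{ otherwise.} \\[3pt]
H_i(\bar u,z): & \neg R_i(\bar u) \wedge z \notin \bar u. \\[3pt]
Q_i(\bar u,z,w): & H_i(\bar u,z) \text{ if $i$ is released, and otherwise} \\[2pt]
& H_i(\bar u,z) \vee \bigl[ R_i(\bar u) \wedge \bigl( d_{m_i}(\bar u) < j_i \vee d^-_{m_i}(\bar u z) > j_i \bigr) \bigr]. \\[3pt]
W_e(\bar x,w): & \top \text{ if } \ell_e = \omega, \text{ and } d_{\ell_e}(\bar x) < e \text{ otherwise.}
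\end{array}
\]
Let $T^*$ be the theory of the closed structures, and let $T$ be its reduct to $\mc{L}_0$. We say that $\bar u$ \emph{has label $(i,r)$} if $\exists w\, L_{i,r}(\bar u,w)$.

Informally, the guards work as follows. If $i$ is frozen, then $R_i$ makes some point $c$ algebraic over a given $j_i$-tuple $\bar b$. The labels force a computable model to choose $c$ before it knows whether $i$ is frozen. If $i$ is released, then $R_i$ is empty, and the model must find another way to keep $c$ from increasing its dimension. It can do so with an edge $H_i(\bar b c,z)$, provided that it can safely assert $Q_i(\bar b c,z,w)$ in both cases. The guard of $Q_i$ allows this when $\bar b c$ has dimension less than $j_i$, and also when $\bar b c z$ has dimension greater than $j_i$. A model with basis $\bar b$ has neither option.

\begin{lemma}\label{lem:def}
The following hold in every model of $T^*$.
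\begin{enumerate}
\item $P(\bar x) \leftrightarrow \neg \exists w\, P'(\bar x,w)$ whenever $P'$ is defined.
\item $R_i(\bar u)$ holds if and only if $\bar u$ has label $(i,r)$ for some finite $r \geq |E_i|$. In this case $\bar u$ has all of the labels $(i,r)$.
\item $H_i(\bar u,z) \leftrightarrow \neg R_i(\bar u) \wedge \exists w\, Q_i(\bar u,z,w)$.
\item For each $i$ and $\bar u$ there is at most one edge of the form $R_i(\bar u)$ or $H_i(\bar u,z)$. Such an edge lies in a set $X \supseteq \bar u$ if and only if $R_i(\bar u) \vee (\exists z \in X)\, \exists w\, Q_i(\bar u,z,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
These follow from Lemma \ref{lem:total} and the list of guards. For the first sentence of (4), note that two edges $H_i(\bar u,z)$ and $H_i(\bar u,z')$ would make a template with one new point overfull.
\end{proof}

Thus $T^*$ is a definitional expansion of $T$. By Theorem \ref{thm:hru}, $T$ is strongly minimal with $\acl(\emptyset)$ infinite, and its dimension function is $d$.

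Given any computable $\mc{L}_0$-structure, whether or not it is a model of $T$, we use (1)--(3) to interpret the other symbols. The symbols of level $l$, other than the $R_i$ and $H_i$, are then uniformly $\Pi^0_l$. Hence the labels are uniformly $\Sigma^0_1(Z)$, and the relations $R_i$, $\exists w\, Q_i$, and $\exists w\, W_e$ are uniformly $\Sigma^0_2(Z)$. Counting edges by means of (4), we obtain the following.

\begin{lemma}\label{lem:dim}
In a computable model of $T$, the relation $d(\bar x) \leq r$ is $\Sigma^0_2(Z)$.
\end{lemma}

\section{Building computable copies}\label{sec:build}

We now show that a released index $i$ can only obstruct the model of dimension $j_i$.

\begin{proposition}\label{prop:build}
Let $k \leq \omega$. Suppose that $j_i \neq k$ for every released $i$. If $k = \omega$, suppose also that $\ell_e = \omega$ for every $e$. Then the model of $T$ of dimension $k$ has a computable copy.
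\end{proposition}

\begin{proof}
We build two $\mc{L}$-structures $\mc{M}^\circ$ and $\mc{M}$ with domain $\omega$ and the same computable $\mc{L}_0$-reduct. The second will be closed and of dimension $k$.

\medskip
\noindent\emph{Construction.} Let $A_t$ be the finite set of points present after step $t$. New points are always the least unused numbers. If $k$ is finite, then $A_0$ consists of $k$ \emph{basis points} with no edges. If $k = \omega$, then $A_0$ is empty.

Divide the spare symbols computably among the steps $t \geq 1$, giving each step infinitely many of each arity. If $P$ is given to step $t$, we say that $P, P', P'', \ldots$ \emph{belong to} step $t$. For each finite $F \subseteq \omega$, effectively choose one template from each isomorphism class over $F$. For such a template $\pi$, let $t(\pi)$ be the least $t$ such that $F \subseteq A_t$ and no symbol of $\pi$ belongs to a step after $t$. Write $A_\pi = A_{t(\pi)}$.

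An \emph{attempt} is a tuple $(\pi,q,p_0,\ldots,p_h)$, where $1 \leq q \leq \mu(\pi)$, $h$ is the largest level of a symbol of $\pi$, and $p_0,\ldots,p_h \in \omega$. Step $t \geq 1$ treats the first untreated attempt with $t(\pi) < t$, so every attempt is treated exactly once. The step consists of three operations.
\begin{enumerate}[label=(\roman*)]
\item If $k = \omega$, add at least one new basis point, with no edges. Add enough that the number of basis points exceeds $j_i$ for every $R_i$ occurring in $\pi$.
\item Let $\bar a$ list all current basis points. For each edge of $\pi$ of the form $R_i(\bar u)$, add a new point $z$, called the \emph{target} of that edge. Add an edge $G(\bar a,z)$, where $G$ is an unused spare symbol of step $t$.
\item Add a set $C_t$ of new points, identify it with the set of new points of $\pi$, and \emph{propose} the edges of $\pi$.
\end{enumerate}

Below we attach to $(\pi,q)$ sentences of arithmetic $\lambda_0,\ldots,\lambda_h$, where $\lambda_l$ is $\Sigma^0_{l+1}$. We write $\lambda_l$ as $\exists p\, \theta_l(p)$, where $\theta_l$ is $\Pi^0_l$ and holds of at most one $p$.\footnote{For $l = 0$, where $\Pi^0_0$ means decidable, take the least witness. For $l > 0$, write the sentence as $\exists x \forall y\, \rho(x,y)$ with $\rho$ computable in $\emptyset^{(l-1)}$, and let $p$ code a witness $x$ together with the least counterexample $y$ for each $x' < x$.} A proposed edge of level $l$ is \emph{accepted} if
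\[ \theta_0(p_0) \wedge \cdots \wedge \theta_l(p_l). \]
Accepted edges are put into $\mc{M}^\circ$. Rejected edges are also put into $\mc{M}^\circ$, but with a different symbol. To choose it, reserve for each proposed edge its own infinite computable list of unused spare symbols of step $t$ of the right arity. Rejection is $\Sigma^0_1(Z)$; if $Z$ discovers it at time $s$, use the $s$th symbol on the list.

The atomic facts of level $l$ in $\mc{M}^\circ$ are therefore uniformly $\Pi^0_l$. For facts about $A_t$, we can compute indices from the sentences used in the first $t$ steps. Finally, obtain $\mc{M}$ from $\mc{M}^\circ$ as follows. Whenever $R_i(\bar u)$ is an accepted edge with target $z$ and $i$ is released, replace it by $H_i(\bar u,z)$. We say that this edge is \emph{moved}.

Renaming or moving an edge does not change which points of $C_t$ it meets. So in $\mc{M}$, operation (iii) still adjoins a template, and every operation is a self-sufficient extension. It follows that in $\mc{M}$
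\begin{equation}\label{eq:basis}
\delta(X) \geq \#\{\text{basis points in } X\}, \quad \text{with equality when } X = A_t.
\end{equation}

It remains to define the sentences. Let $\mc{A}^\circ$ and $\mc{A}$ be the substructures of $\mc{M}^\circ$ and $\mc{M}$ on $A_\pi$. For $l \leq n$, the sentence $\lambda_l$ says:
\begin{enumerate}[label=(\alph*)]
\item the reduct of $\mc{A}^\circ[\pi]$ to the symbols of $\pi$ of level at most $l$ is bounded;
\item the edges of $\pi$ of level $l$, other than $R_i$-edges, satisfy their guards in $\mc{A}^\circ[\pi]$;
\item if $l = h$, then $\chi_{\mc{A}^\circ}(\pi) + q \leq \mu(\pi)$.
\end{enumerate}
If $h = n+1$, the sentence $\lambda_{n+1}$ says that (a)--(c) hold with $\mc{A}$ in place of $\mc{A}^\circ$, and also that
\begin{enumerate}[label=(\alph*),start=4]
\item $i$ is frozen whenever $R_i$ occurs in $\pi$.
\end{enumerate}
These sentences refer only to steps which precede every attempt at $\pi$. So the following claim shows that the construction is an effective recursion.

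\begin{claim}
The sentence $\lambda_l$ is $\Sigma^0_{l+1}$, uniformly in $\pi$, $q$, and indices for the atomic facts of $\mc{A}^\circ$.
\end{claim}

\begin{proof}
Let $l \leq n$. Conditions (a) and (c) are Boolean combinations of $\Pi^0_l$ facts. The guard of a symbol $P'$ of level $l$ is the negation of a $\Pi^0_{l+1}$ fact. The guard of $L_{i,r}$ is equivalent to ``$r < |E_i|$ or $R_i(\bar u)$'', which is $\Sigma^0_{n+1}$.

We must now show that $\lambda_{n+1}$ is $\Sigma^0_2(Z)$. Condition (d) is $\Sigma^0_2(Z)$, and the atomic facts of $\mc{A}^\circ$ are $\Pi^0_1(Z)$. Given (d), the only symbols of $\pi$ on which $\mc{A}$ and $\mc{A}^\circ$ can differ are the $H_i$, and the $H_i$-facts of $\mc{A}$ are $\Pi^0_2(Z)$. Since (a) and (c) are preserved by deleting edges, they are $\Sigma^0_2(Z)$.

Before turning to (b), we observe that in $\mc{A}[\pi]$ the conditions
\begin{equation}\label{eq:sigma2}
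d_m(\bar x) \leq r \qquad \text{and} \qquad d^-_m(\bar x) > r
\end{equation}
are both uniformly $\Sigma^0_2(Z)$. To see this, let $R_i(\bar u)$ be an edge of $\mc{A}^\circ$ with target $z$ and $i < m$, and let $X \supseteq \bar u$. This edge contributes a $\Gamma_m$-edge to $X$ exactly when $i$ is frozen or $z \in X$, which is $\Sigma^0_2(Z)$. It contributes a $\Gamma^-_m$-edge exactly when either $m_i \leq m$, or $i$ is released and $z \in X$, which is $\Pi^0_2(Z)$. Every other contribution is given by a $\Pi^0_1(Z)$ condition, and there are only finitely many sets $X$.

We consider the nontrivial guards of level $n+1$ in turn, assuming (a) and (d).

\smallskip
\emph{The guard of $H_i(\bar u,z)$.} This may be evaluated in $\mc{A}^\circ[\pi]$ instead. The answer could differ only if $R_i(\bar u)$ is an edge of $\mc{A}^\circ$ which is moved to some $H_i(\bar u,z')$. But then $z$ is a new point of $\pi$, and (a) fails.

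\smallskip
\emph{The guard of $W_e(\bar x,w)$.} If $k = \omega$ this is $\top$, so suppose that $k$ is finite. For $e \leq k$, we give the construction the finitely many values $\ell_e$ in advance and use \eqref{eq:sigma2}. For $e > k$ we have $d(\bar x) \leq \delta(\mc{A}[\pi]) = k < e$. So the guard holds exactly when $d_m(\bar x) < e$ for some finite $m \leq \ell_e$, and this is $\Sigma^0_2(Z)$.

\smallskip
\emph{The guard of $Q_i(\bar u,z,w)$.} We claim that this is equivalent to the disjunction of the following three $\Sigma^0_2(Z)$ conditions, where $d_m$ and $d^-_m$ are evaluated in $\mc{A}[\pi]$.
\begin{enumerate}[label=(Q\arabic*)]
\item $H_i(\bar u,z)$ holds in $\mc{A}^\circ[\pi]$.
\item $R_i(\bar u)$ holds in $\mc{A}^\circ[\pi]$, and there is a finite $m$ such that $m = m_i$ and either $d_m(\bar u) < j_i$ or $d^-_m(\bar u z) > j_i$.
\item $R_i(\bar u)$ is an edge of $\mc{A}^\circ$ with target $z$, and either $k > j_i$, or $d_m(\bar u) < j_i$ for some finite $m \leq m_i$.
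\end{enumerate}
Suppose that $i$ is released. Then (Q2) is false, and $k \neq j_i$ by hypothesis. If $k < j_i$, then $d_m(\bar u) \leq k < j_i$ for all large $m$. So whether $k < j_i$ or $k > j_i$, (Q3) says exactly that $H_i(\bar u,z)$ is a moved edge. This proves the equivalence in this case.

Suppose that $i$ is frozen, and let $m = m_i$. The guard is equivalent to (Q1) or (Q2), so we must check that (Q3) implies (Q2). For the second alternative in (Q3), this is the monotonicity of $d_m$. So suppose that $k > j_i$ and $d^-_m(\bar u z) \leq j_i$. Let $s$ be the step which added $z$. By absoluteness, the last inequality is witnessed by some $X \subseteq A_s$. The only edge of $A_s$ through $z$ is $G(\bar a,z)$, where $|\bar a| > j_i$. By \eqref{eq:basis}, $X$ does not contain all of $\bar a$. So $X \setminus \{z\}$ has the same edges as $X$, and $d_m(\bar u) \leq d^-_m(\bar u) < j_i$. Thus (Q2) holds.
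\end{proof}

\noindent\emph{Verification.} Call a step \emph{successful} if all of its proposed edges are accepted and none is moved. By (d), a step which accepts an edge of level $n+1$ is successful.

\begin{claim}
Every edge of $\mc{M}$ satisfies its guard.
\end{claim}

\begin{proof}
This is immediate for spare symbols, for $R_i$-edges, and for moved edges. Any other edge was accepted at some step $t$, treating some $\pi$.

If the edge has level $n+1$, then the step is successful and $A_\pi \cup C_t$ is a copy of $\mc{A}[\pi]$. This set is self-sufficient in $\mc{M}$, since its predimension is $d(A_\pi)$. So the guard holds by (b) and absoluteness.

Suppose that the edge is $P'(\bar x,w)$. The symbol $P$ does not belong to step $t$ and is not an $H_i$. So every $P$-edge of $\mc{M}$ lying in $A_\pi \cup C_t$ is an edge of $\mc{A}^\circ[\pi]$, and (b) gives $\mc{M} \models \neg P(\bar x)$.

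Finally, suppose that the edge is $L_{i,r}(\bar u,w)$ with $r \geq |E_i|$. Then $i$ is frozen, and by (b) $R_i(\bar u)$ is an edge of $\mc{A}^\circ$ or of $\pi$. In the second case it is accepted, as it has the same level as $L_{i,r}$. So it is an edge of $\mc{M}$.
\end{proof}

\begin{claim}\label{cl:solutions}
The number $\chi_{\mc{M}}(\pi)$ is equal to $\chi_{\mc{A}}(\pi)$ plus the number of successful steps treating $\pi$. If there is such a step, then $\chi_{\mc{M}}(\pi) \leq \mu(\pi)$.
\end{claim}

\begin{proof}
Each successful step $t$ treating $\pi$ gives a solution $C_t$. Conversely, let $D$ be a solution which is not contained in $A_\pi$. By Lemma \ref{lem:count}(1), the points of $D$ are all added by a single operation of some step $t > t(\pi)$, and hence so are its edges. No symbol of $\pi$ belongs to step $t$, so the operation is (iii). By \eqref{eq:min}, $D = C_t$ and $D$ uses every edge added by the operation. None of these edges has a symbol belonging to step $t$, and none passes through a target of step $t$. So the step is successful, and its template is $\pi$. This proves the first statement.

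Because the witnesses $p_l$ are unique, there is at most one successful step for each pair $(\pi,q)$. If there is one, then (c) gives $q \leq \mu(\pi) - \chi_{\mc{A}}(\pi)$. (When $h \leq n$, the structures $\mc{A}$ and $\mc{A}^\circ$ agree on the symbols of $\pi$, since no edge of the step is moved.) The second statement follows.
\end{proof}

\begin{claim}
$\mc{M}$ is bounded.
\end{claim}

\begin{proof}
Suppose not. Consider the first operation after which some template $\sigma$ is overfull, and suppose that it is part of step $t$, treating $\pi$. Lemma \ref{lem:count}(2) gives a solution $D$ of $\sigma$ all of whose edges are added by this operation. Each symbol of $\sigma$ occurs on at least two edges of $A_t$, whereas each spare symbol of step $t$ occurs on at most one. So the operation is (iii), and the edges of $D$ are accepted. By the same lemma we may assume that $D \subseteq C_t$ or $|D| = 1$.

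We first show that no edge of $D$ is a moved edge $H_i(\bar u,z)$. The target $z$ cannot be in the base of $\sigma$, because $A_t$ has only one $H_i$-edge through $z$. So we would have $D = \{z\}$, and a second solution would give an edge $H_i(\bar u,z')$. As $\bar u$ meets $C_t$, this edge is also added at step $t$. It is not moved, since $R_i(\bar u)$ has only one target. So it is an accepted edge of level $n+1$, and step $t$ is successful. This is impossible, as the step has a moved edge.

Let $\Gamma$ be the set of symbols of $\sigma$, and let $l$ be the largest of their levels. Each symbol of $\Gamma$ occurs on an accepted, unmoved edge of step $t$. Hence $\lambda_l$ is true, and every edge of $\pi$ with a symbol in $\Gamma$ is accepted and unmoved. No moved edge of step $t$ has its symbol in $\Gamma$, because if some $H_i$ is in $\Gamma$ then the step is successful. So, after passing to $\Gamma$-reducts, $A_t$ is the free amalgam of $A_t \setminus C_t$ and $\mc{A}[\pi]$ over $A_\pi$. The first factor is bounded by the choice of the operation. The second is bounded by (a), since $\mc{A}$ and $\mc{A}^\circ$ agree on $\Gamma$ when $l \leq n$.

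By Lemma \ref{lem:amalg}, $\sigma$ has its base in $A_\pi$ and has a solution inside $C_t$. By \eqref{eq:min}, this solution is $C_t$ and uses all of the edges of $\pi$. So $\sigma$ is isomorphic to $\pi$ over the same base, and step $t$ is successful. This contradicts Claim \ref{cl:solutions}.
\end{proof}

We have shown that $\mc{M} \in \mc{K}$. To see that $\mc{M}$ is closed, suppose that $\mc{M}[\pi] \in \mc{K}$. Then its self-sufficient substructure $\mc{A}[\pi]$ is in $\mc{K}$, and the guards of the $R_i$ give (d). It follows that $\mc{A}$ and $\mc{A}^\circ$ agree on the symbols of $\pi$ of level at most $n$, and on the symbols occurring in their guards. So (a) and (b) hold at every level. For each $q \leq \mu(\pi) - \chi_{\mc{A}}(\pi)$, all of the sentences $\lambda_l$ are therefore true, and the attempt which lists their witnesses gives a successful step. By Claim \ref{cl:solutions}, $\chi_{\mc{M}}(\pi) = \mu(\pi)$. So $\pi$ is overfull in $\mc{M}[\pi]$, a contradiction.

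Thus $\mc{M} \models T^*$. By \eqref{eq:basis}, the basis points are independent and every $A_t$ is algebraic over them, so $\mc{M}$ has dimension $k$. Its atomic facts of level $0$ are those of $\mc{M}^\circ$, and these are decidable.
\end{proof}

\section{Preventing computable copies}\label{sec:prevent}

We now choose the parameters. The sets $E_i$ deal with the models of finite dimension, and the ordinals $\ell_e$ deal with the saturated model.

\subsection{Finite dimensions}

\begin{proposition}\label{prop:finite}
Let $J \subseteq \omega$ be $Z$-computable. There are uniformly $Z$-computable sets $E_i$ such that:
\begin{enumerate}
\item $j_i \in J$ for every released $i$;
\item for every choice of the $\ell_e$, no computable model of $T$ has its dimension in $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $J$ is empty, let every $E_i$ be empty. Otherwise, since $Z \geq_T \emptyset''$, we can $Z$-computably list all pairs $(\mc{N},\bar b)$ where $\mc{N}$ is a computable $\mc{L}_0$-structure with domain $\omega$ and $\bar b$ is a tuple with $|\bar b| \in J$. For each pair, we must ensure that $\mc{N}$ is not a model of $T$ with basis $\bar b$.

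Given $\mc{N}$, an index $i$, and a tuple $\bar u$, let $\Phi_m$ be the following statement. There is a set $X$ with $\bar u \subseteq X \subseteq \{0,\ldots,m-1\}$ which has at least $|X| - j_i$ \emph{items}, where an item is either
\begin{itemize}
\item an edge lying in $X$ whose symbol is in $\Gamma_m$ and is not of the form $R_{i'}$ or $H_{i'}$, or
\item a pair $(i',\bar v)$ with $i' < m$ and $\bar v$ from $X$ such that
\[ (\exists z \in X)\, \exists w\, Q_{i'}(\bar v,z,w) \quad \text{or} \quad \bigl(i' \neq i \text{ and } R_{i'}(\bar v)\bigr). \]
\end{itemize}
Note that $\Phi_m$ implies $\Phi_{m+1}$. If $\mc{N} \models T$, then by Lemma \ref{lem:def}(4) distinct items correspond to distinct $\Gamma_m$-edges lying in $X$. The only such edges which can be missed are $R_i$-edges.

By the recursion theorem we may use an index for $(E_i)_{i \in \omega}$ as a uniformly $Z$-c.e.\ sequence. Then $\Phi_m$ is uniformly $\Sigma^0_2(Z)$. Write it as $\exists p\, \forall y\, \rho(m,p,y)$, where $\rho$ is total and $Z$-computable, uniformly in $\mc{N}$, $i$, and $\bar u$.

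\medskip
\noindent\emph{Construction.} We use $Z$ as an oracle and work on the tree $(\omega \cup \{\infty\})^{<\omega}$. The nodes of a given length all work for the pair $(\mc{N},\bar b)$ in that position of our list. At stage $s$ we visit $s$ nodes, starting at the root and following the outcomes.

When a node is first visited, say at stage $s$, it is assigned an unused index $i > s$ with $j_i = |\bar b|$. Only this node puts numbers into $E_i$. Suppose that it is visited at stage $s$, and let $r$ be the current size of $E_i$. The node \emph{advances} in the following cases.
\begin{itemize}
\item If $r = 0$, it advances if label $(i,1)$ has appeared in $\mc{N}$ by stage $s$ on $\bar b c$ for some $c < s$. It then permanently sets $\bar u = \bar b c$ for the least such $c$.
\item If $r > 0$, let $m$ be the current maximum of $E_i$. The node advances if label $(i,r+1)$ has appeared on $\bar u$ by stage $s$, and for all $m', p \leq m$ there is $y < s$ with $\neg\rho(m',p,y)$.
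\end{itemize}
If the node advances, it puts $s$ into $E_i$ and takes outcome $\infty$. Otherwise it takes outcome $r$.

\medskip
\noindent\emph{Verification.} The sets $E_i$ are uniformly $Z$-computable, and (1) is clear. Once a node leaves a finite outcome, it never returns to it. A node which is visited infinitely often either takes outcome $\infty$ infinitely often or settles on a finite outcome. So for each pair $(\mc{N},\bar b)$ there is a node $\tau$ working for it which is visited infinitely often. Let $i$ be the index of $\tau$.

\begin{claim}\label{cl:tree}
Suppose that $E_i$ has a largest element $m$. Then every $i' < m$ with $m_{i'} > m$ is released.
\end{claim}

\begin{proof}
The index $i'$ is assigned to a node $\nu \neq \tau$ which is first visited before stage $m$ and which advances after stage $m$. The node $\nu$ cannot extend $\tau$, because the outcome which $\tau$ takes after stage $m$ was never taken earlier. If $\nu$ and $\tau$ were incomparable, then the visits to $\nu$, $\tau$, $\nu$, $\tau$, in that order, would force their longest common initial segment to return to a finite outcome after leaving it. So $\tau$ extends $\nu$. The outcome of $\nu$ along $\tau$ is taken both before and after an advance of $\nu$, so it is $\infty$. It is taken infinitely often, and so $E_{i'}$ is infinite.
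\end{proof}

Suppose towards a contradiction that $\mc{N}$ is a model of $T$ with basis $\bar b$.

First suppose that $i$ is released. Then $\tau$ advances infinitely often, so every $\Phi_m$ is false. But $d(\bar u) = j_i$, so $\delta(X) = j_i$ for some finite $X \supseteq \bar u$. As $R_i$ is empty, $X$ witnesses $\Phi_m$ for all large $m$. This is a contradiction.

So $i$ is frozen. Let $r = |E_i|$. By Lemma \ref{lem:total} there is $c$ with $R_i(\bar b c)$, and this tuple has label $(i,1)$. Hence $r > 0$. Let $m = m_i$. At its last advance $\tau$ saw label $(i,r)$ on $\bar u$. By Lemma \ref{lem:def}(2), $R_i(\bar u)$ holds and $\bar u$ has label $(i,r+1)$. Since $\tau$ never advances again, $\Phi_m$ must be true. Let $X$ witness this.

By Claim \ref{cl:tree}, the symbols in $\Gamma_m \setminus \Gamma^-_m$ have no edges. So the items of $X$ show that
\begin{equation}\label{eq:small}
d^-_m(\bar u z) \leq j_i \quad \text{for every } z \in X.
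\end{equation}
On the other hand $\bar b$ is independent, so $\delta(X) \geq j_i$. Every edge lying in $X$ must therefore correspond to an item. In particular $(i,\bar u)$ is an item, so $Q_i(\bar u,z,w)$ holds for some $z \in X$ and some $w$. But its guard is false. Indeed, $H_i(\bar u,z)$ fails because $R_i(\bar u)$ holds, $d_m(\bar u) \geq d(\bar b) = j_i$, and $d^-_m(\bar u z) \leq j_i$ by \eqref{eq:small}. This contradiction proves (2).
\end{proof}

\subsection{Infinite dimension}

\begin{proposition}\label{prop:infinite}
There is a choice of the $\ell_e$ such that, for every choice of the $E_i$, the theory $T$ has no computable model of infinite dimension.
\end{proposition}

\begin{proof}
Let $U \subseteq \omega \setminus \{0\}$ be $\Pi^0_3(Z)$ but not $\Sigma^0_3(Z)$. Write $e \in U \Longleftrightarrow \forall m\, \psi(e,m)$, where $\psi$ is $\Sigma^0_2(Z)$. Let $\ell_e$ be the least $m$ such that $\psi(e,m)$ fails, and let $\ell_e = \omega$ if there is none. Then the relation $m \leq \ell_e$ is $\Sigma^0_2(Z)$, as required.

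By Lemma \ref{lem:total} and the guard of $W_e$, in a model of infinite dimension we have
\[ e \in U \Longleftrightarrow \exists x_1, \ldots, x_e\, \bigl( d(\bar x) \geq e \wedge \exists w\, W_e(\bar x,w) \bigr). \]
If the model were computable, the right-hand side would be $\Sigma^0_3(Z)$ by Lemma \ref{lem:dim}.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n \geq 2$ such that $J = \omega \setminus S$ is computable in $Z = \emptyset^{(n)}$, and choose the $E_i$ by Proposition \ref{prop:finite}. If $\omega \in S$, let every $\ell_e$ be $\omega$. Otherwise choose the $\ell_e$ by Proposition \ref{prop:infinite}. By these two propositions, $\Spec(T) \subseteq S$. Every $k \in S$ satisfies the hypotheses of Proposition \ref{prop:build}, so $S \subseteq \Spec(T)$.
\end{proof}

\section{Spectra and Scott rank}\label{sec:scott}

We write $\exists_r$ and $\forall_r$ for the classes of finitary formulas with $r$ alternating blocks of quantifiers. Recall that tuples with the same quantifier-free type are $\leq_0$-related, and that for $r > 0$ we have $\bar a \leq_r \bar b$ if for every $r' < r$ and every $\bar d$ there is $\bar c$ with $\bar b \bar d \leq_{r'} \bar a \bar c$. Theorem \ref{thm:char} follows from the proof of Theorem \ref{thm:main} and the next two lemmas.

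\begin{lemma}
For each theory $T$ of Section \ref{sec:theories}, the countable saturated model has finite Scott rank.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:def}, each symbol of $\mc{L}$ is defined by an $\exists_{n+2}$ formula of $\mc{L}_0$. Suppose that $\bar a \equiv_{n+2} \bar b$. By Karp's theorem, the same finite patterns of edges occur over $\bar a$ as over $\bar b$. In particular $d(\bar a) = d(\bar b)$.

Choose $A \supseteq \bar a$ with $\delta(A) = d(\bar a)$. There is an injection which sends $\bar a$ to $\bar b$ and sends the edges of $A$ to edges. Its image $B$ has $\delta(B) \leq \delta(A) = d(\bar b)$. So $B$ has no other edges and is self-sufficient. By Theorem \ref{thm:hru}, $\bar a$ and $\bar b$ have the same type, and so they are automorphic.
\end{proof}

The second lemma is a quantifier count of the same kind as Nies's \cite{Nies}.

\begin{lemma}
Let $T$ be a strongly minimal theory which is not countably categorical. If $\mc{M}_\omega$ has finite Scott rank, then $\Spec(T)$ is arithmetical.
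\end{lemma}

\begin{proof}
In $\mc{M}_\omega$, if every $\forall_r$ formula true of $\bar a$ is true of $\bar b$, then $\bar a \leq_r \bar b$. This follows by induction on $r$: for $r' < r$, the $\forall_{r'}$-type of $\bar b \bar d$ is finitely satisfiable over $\bar a$, and so by saturation it is realized by some $\bar a \bar c$. Hence there is $r$ such that complete types are determined by their $\forall_r$ parts. By compactness, every formula is equivalent modulo $T$ to a member of the class $\mc{B}$ of Boolean combinations of $\forall_r$ formulas.

We may assume that $T$ has a computable model. Then the set of $\forall_{r+2}$ sentences in $T$ is computable in $\emptyset^{(r+2)}$. For each $\psi \in \mc{B}$, this set contains a sentence saying that $\exists y\, \psi$ is equivalent to some member of $\mc{B}$. So it axiomatizes $T$, and $\emptyset^{(r+2)}$ can convert any formula into an equivalent one in $\mc{B}$.

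It follows that the set of indices of computable models of $T$ is arithmetical, and that the elementary diagrams of these models are uniformly computable in $\emptyset^{(r+2)}$. Algebraicity is c.e.\ in the elementary diagram, so the set of finite dimensions of computable models is arithmetical. This set is $\Spec(T) \cap \omega$, shifted by the dimension of the prime model.
\end{proof}

\end{document}
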